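\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\B}{\mathfrak B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
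\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\cdet}{\operatorname{cdet}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title{Nilpotent Opers and the $F$-signature of Moduli of Parabolic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We set up a spectral description, in terms of nilpotent opers, of the Frobenius direct image of $K^{(1-p)/2}$ on the moduli stack of parabolic bundles with full flags. After a general twist of bounded rank, all its composition factors are tensor products of exterior powers of the universal bundle at distinct points. It follows that, on the Fano moduli space, every parabolic theta function of anticanonical degree at most $(\frac12-\frac Cp)p^e$ splits off from the $e$-th Frobenius direct image. The constant $\frac12$ is optimal. As a result, the limit $F$-signature of the anticanonical ring exists, in every rank and genus and for every pointed curve, and we give a closed formula for it.
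\end{abstract}

\maketitle

\section{Introduction}

Soon after Hitchin \cite{Hit87} found his integrable system, Beauville, Narasimhan and Ramanan \cite{BNR} used its generic fibers to study theta functions on moduli spaces of bundles. Su, Wang and Wen \cite{SWW} carried this over to parabolic bundles in arbitrary characteristic. They described the generic fibers, computed the dimension of the global nilpotent cone, and embedded parabolic theta functions into abelian ones.

In characteristic $p$ theta functions carry a further structure, the Frobenius map. Since the work of Mehta and Ramadas \cite{MR96}, a basic question has been which theta functions split off from a Frobenius direct image. The asymptotic answer is recorded by the $F$-signature of the ring of theta functions. In this paper we determine it, up to $O(1/p)$, for the anticanonical ring of the moduli of parabolic bundles with full flags. Our tool is the quantized parabolic Hitchin system. Opers take the place of spectral curves, and the nilpotent cone enters through the $p$-curvature.

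To state the results, let $X$ be a smooth projective connected curve of genus $g$ over an algebraically closed field $k$. Fix a nonempty finite set $D\subset X$ and a rank $r\ge2$, and put
\[
\chi=2g-2+|D|,\qquad N=\tfrac12r(r-1),\qquad n=N\chi+(r-1)(g-1).
\]
We assume throughout that $(r-1)\chi\ge3$. This is automatic for $g\ge2$.

Let $\B$ be the stack of rank $r$ bundles with trivialized determinant and a full flag at each point of $D$. It is smooth of dimension $n$. Let $\M$ be the moduli space of those bundles that are semistable for the weights $0,\frac1r,\dots,\frac{r-1}r$. This is the Fano model of $\B$, and its anticanonical ring
\[
R=\bigoplus_{j\ge0}R_j,\qquad R_j=H^0(\M,-jK_\M)=H^0(\B,K_\B^{-j}),
\]
consists of the parabolic theta functions of level $2rj$ and weight $2j\rho$ at each point of $D$.

Suppose that $\operatorname{char}k=p$, and write $F$ for the Frobenius. We say that $f\in R_j$ is \emph{$p^e$-split} if the map $\sO_\M\to F^e_*\sO_\M(-jK_\M)$ defined by $f$ has a left inverse.

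\begin{theorem}\label{main-split}
There is a constant $C=C(r,g,|D|)$ with the following property. For every $p>C$, every pointed curve $(X,D)$ in characteristic $p$, and every $e\ge1$, all nonzero elements of $R_j$ with
\[
j\le\Big(\frac12-\frac Cp\Big)p^e
\]
are $p^e$-split.
\end{theorem}

By duality, $\frac12$ cannot be replaced by a larger number on any Fano variety. In the language of Pande \cite{Pan23}, the theorem says that the Frobenius alpha invariant satisfies $\frac12-\frac Cp\le\alpha_F(\M)\le\frac12$.

Recall that the \emph{$F$-signature} is $s(R)=\lim_e a_e/p^{e(n+1)}$, where $a_e$ is the largest rank of a free summand of $F^e_*R$; see \cite{Tuc12}. Define
\begin{equation}\label{gamma}
\gamma=\frac{r^{1+r^2\chi/2}}{(2\pi)^{N\chi}}\sum_\mu\frac{\epsilon(\mu)^{|D|}}{\prod_{a<b}(\mu_a-\mu_b)^\chi}.
\end{equation}
The sum runs over the integers $\mu_1>\dots>\mu_r=0$ that are pairwise distinct modulo $r$, and $\epsilon(\mu)$ is the sign of $\prod_{a<b}\sin(\pi(\mu_a-\mu_b)/r)$.

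\begin{theorem}\label{main-sig}
Uniformly in the pointed curve,
\[
s(R)=\frac{\gamma}{n+1}+O\Big(\frac1p\Big),\qquad\text{and}\qquad\frac{\gamma}{n+1}=\frac{(-K_\M)^n}{2^n(n+1)!}.
\]
In particular, for every complex pointed curve, the $F$-signatures of the reductions of $R$ modulo $p$ converge to $\gamma/(n+1)$ as $p\to\infty$.
\end{theorem}

This is the largest value allowed by the dimension and the volume. For $r=2$, the number $\gamma$ is the coefficient of $x^{\chi-1}$ in $\sec x+\tan x$. The smallest case is that of five points on $\PP^1$, where $\M$ is a del Pezzo surface of degree four and the limit is $\frac16$.

Both theorems come from a structure theorem on the stack. Let $\E$ be the universal bundle and $m=2r^2\chi$. For a reduced divisor $y=y_1+\dots+y_m$ disjoint from $D$, put
\[
\sL=K_\B^{(1-p)/2},\qquad\sW=\E_{y_1}\otimes\dots\otimes\E_{y_m},\qquad\sF_y=F_*(\sL\otimes\sW).
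\]
We shall see that $\sF_y$ is an iterated extension of bundles $\bigotimes_xL(\lambda_x)(\E_x)$, where $L(\lambda)$ is the simple $\SL_r$-module of highest weight $\lambda$ and almost all $\lambda_x$ vanish. We call them the composition factors of $\sF_y$.

On the spectral side we have the opers $H$ with nilpotent $p$-curvature, nilpotent residues along $D$, and simple apparent singularities at $y$ (Definition \ref{def-oper}). Their $p$-curvature is regular nilpotent outside an effective divisor $\Sp(H)$, the \emph{spike divisor}.

\begin{theorem}[Spectral description]\label{main-spec}
Let $p$ be large in terms of $r$, $g$ and $|D|$.
\begin{enumerate}
\item[(a)] For each composition factor $\bigotimes_xL(\lambda_x)(\E_x)$ of $\sF_y$ there is a nilpotent oper $H$ of type $(D,y)$ such that
\[
\sum_x(\lambda_{x,1}-\lambda_{x,r})\cdot x\ \le\ \Sp(H).
\]
\item[(b)] For every $(X,D)$ and general $y$, each composition factor has the form $\bigotimes_x\wedge^{i_x}\E_x$. Moreover $H^0(\sF_y)\otimes\sO$ is a direct summand of $\sF_y$.
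\end{enumerate}
\end{theorem}

The auxiliary points $y$ are what allows us to treat every curve, and not only a general one. Moving them pushes the opers into general position in the nilpotent cone. Their number does not depend on $p$, so they cost only the error $C/p$.

Let us indicate how this relates to earlier work. Frobenius splitting of moduli of parabolic bundles was proved in rank two, for general curves, in \cite{MR96}. Sun and Zhou \cite{SZ20} proved that the complex moduli spaces are of globally $F$-regular type. Carvajal-Rojas, Schwede and Tucker \cite{CST18} asked whether the $F$-signatures of the reductions of a klt singularity stay away from zero. Lower bounds were obtained by Takagi and Yamaguchi \cite{TY25}, by Liu and Pande \cite{LP26}, and by Trung and Truong \cite{TT26}. The last paper gives $\liminf_p\alpha_F\ge\min\{1,\delta\}/(n+1)$ for an $n$-dimensional Fano variety with stability threshold $\delta$. The limit of the $F$-signatures itself has, to our knowledge, been found only for special classes, such as toric and quotient singularities, quadrics \cite{GM10} and diagonal hypersurfaces \cite{CSTZ}. The bound $\alpha_F\le\frac12$, and the way in which $\alpha_F$ controls the $F$-signature, are due to Pande \cite{Pan23}.

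The proof borrows several ideas. Section \ref{sec2} is an affine version of the theorem of Andersen and Haboush \cite{And80,Hab80} on the Steinberg line bundle. The relation between the quantized Hitchin system and $p$-curvature goes back to Bezrukavnikov and Braverman \cite{BB07} and to Bezrukavnikov and Travkin \cite{BT16}. Nilpotent opers and their spikes were introduced in rank two by Mochizuki \cite{Moc99}; for higher rank see Joshi and Pauly \cite{JP15}. That Hecke correspondences produce the oper equation is due in characteristic zero to Beilinson and Drinfeld \cite{BD}; see also \cite{EFK}. We use the determinant formula of Chervov and Talalaev \cite{CT06} for this equation. Proposition \ref{prop-katz} is modeled on Katz's formula \cite{Kat72} for the $p$-curvature of a Gauss--Manin connection. The bundles in Theorem \ref{main-spec}(b) are those that Hausel and Hitchin \cite{HH22} found as mirrors of very stable upward flows. Finally, the dimension count in Section \ref{sec3} is a de Rham variant of the deformation argument for the nilpotent cone in \cite[Section 6]{SWW}.

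The paper is organized as follows. In Section \ref{sec2} we show that $\sF_y$ comes from a representation of a truncated current group. In Section \ref{sec3} we study nilpotent opers and prove that their spike divisors are reduced for general $y$. In Section \ref{sec4} we connect the two sides and prove Theorem \ref{main-spec}. Section \ref{sec5} contains the proofs of Theorems \ref{main-split} and \ref{main-sig}. The volume is computed in the Appendix.

\begin{remark}
We do not treat partial flags or the case $D=\emptyset$. A full flag forces the $p$-curvature to be generically regular, and our argument depends on this. The constant $C$ is not made explicit.

From now on $p$ is large in terms of $r$, $g$ and $|D|$. Except in Section \ref{sec5}, $F\colon Y\to Y'$ denotes the $k$-linear Frobenius. We identify the points of $X$ and $X'$, and $\B'$ with the stack of parabolic bundles on $X'$.
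\end{remark}

\section{Parabolic bundles and the Frobenius direct image}\label{sec2}

\subsection{The Fano model}
Let $\sE_1\subset\sE$ be a parabolic subbundle of rank $r_1$, with quotient $\sE_2$ of rank $r_2$. For our weights the Riemann--Roch theorem gives
\[
h^1-h^0\ \text{of }\ \mathcal{P}ar\mathcal{H}om(\sE_1,\sE_2)\ =\ \tfrac12r_1r_2\chi+rr_1\big(\text{par-}\mu(\sE_1)-\text{par-}\mu(\sE)\big).
\]
The stack of such pairs has dimension $n$ minus this number. So the bundles that are not stable have codimension at least $\frac12(r-1)\chi>1$. This holds for any fixed determinant.

The stable locus of $\B$ is a $\mu_r$-gerbe over a smooth open set $\M^s\subset\M$, whose complement also has codimension at least two. In characteristic zero, $\M$ is a normal projective variety and $-K_\M$ is an ample $\mathbb Q$-Cartier divisor \cite{MS80,MY20,SZ20}. Pointed curves of given type form a bounded family over $\mathbb Z$. By spreading out over a finite stratification of this family, the same statements hold for all $(X,D)$ once $p$ is large.

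\subsection{Evaluation bundles}
Fix $x_0\in D$. Let $\Bun$ be the stack of $\SL_r$-bundles and $\Gr_x$ the affine Grassmannian at $x$. We use the uniformization of $\Bun$ by $\Gr_{x_0}$, the reducedness of $\Gr_{x}$, and the normality of Schubert varieties \cite{Fal03}.

For a finite subscheme $\Sigma\subset X\setminus D$, put $G_\Sigma=\SL_r(\sO_\Sigma)$. The frames of $\E$ along $\Sigma$ of determinant one form a $G_\Sigma$-torsor. So a representation $V$ of $G_\Sigma$ defines a vector bundle $V(\E)$, which we call an \emph{evaluation bundle}. The simple representations are the products $\bigotimes_xL(\lambda_x)$. We have
\begin{equation}\label{hom}
\Hom(V_1(\E),V_2(\E))=\Hom_{G_\Sigma}(V_1,V_2).
\end{equation}
Indeed, evaluation bundles are trivial on $\Gr_{x_0}$, so a morphism between them is constant there. It commutes with $\SL_r(\sO(X\setminus x_0))$, and this group surjects onto $G_\Sigma$. The same argument applies to bundles with determinant $\sO(-x_0)$.

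\begin{proposition}\label{prop-eval}
We have $R^iF_*(\sL\otimes\sW)=0$ for $i>0$, and $\sF_y$ is an evaluation bundle on $\B'$.
\end{proposition}

\begin{proof}
At a point of $D$, a parabolic bundle is a periodic chain of $r$ lattices. Forgetting one of them defines a $\PP^1$-bundle $\varrho\colon\B\to\B_1$. The bundle $\sW$ comes from $\B_1$, and $\sL$ has degree $p-1$ on the fibers. Since $F_*\sO_{\PP^1}(p-1)$ is trivial, the direct image of $\sL\otimes\sW$ under the relative Frobenius of $\varrho$ comes from $\B_1$. By flat base change, each coherent sheaf $R^iF_*(\sL\otimes\sW)$ is a pull-back along $\varrho'$.

By uniformization, any two points of $\B$ are joined by a chain of fibers of such maps $\varrho$. Hence these sheaves have constant fiber dimension. On the stable locus $F$ is finite and flat. So the higher direct images vanish, and $\sF_y$ is a vector bundle, trivial on all these lines. It is then trivial on Bott--Samelson varieties, and so on Schubert varieties. Thus $\sF_y$ descends to $\Bun'$ and is trivial on $\Gr_x$ for $x\in D$. We omit the primes in the rest of the proof.

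For a bundle $E$ and $x\in X$, let $Y_x(E)$ be the smooth projective variety of diagrams $E\supset E_1\subset E_2$ with both quotients of length one at $x$. It maps to $\Bun$ by $E_2$. Since $H^1(Y_x(E),\sO)=0$, the set of $x$ for which $\sF_y$ is trivial on $Y_x(E)$ is open, and it contains $D$.

This set does not depend on $E$. For $x\ne x_0$, the pull-back of $\sF_y$ to $\Gr_{x_0}\times Y_x(E)$ is trivial along the first factor, so it comes from the second. Let $T$ be the finite complement of this set.

For $x\notin T$, a cofinal family of Schubert varieties in $\Gr_x$ is resolved by towers with sections whose fibers are varieties $Y_x$. So $\sF_y$ is trivial on every finite product of such $\Gr_x$. Let $B$ be the ring of rational functions regular on $T$, and let $V$ be the fiber of $\sF_y$ at the trivial bundle. The trivializations are unique up to a constant. They therefore define an action of $\SL_r(B)$ on $V$, which is algebraic on algebraic families with bounded poles.

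Let $J$ be the set of $f\in B$ for which the elementary matrix $e_{12}(f)$ acts trivially. It is an additive subgroup. It is nonzero, because $B$ contains subspaces of dimension larger than $\dim\GL(V)$. It is stable under multiplication by squares of units, and these generate $B$ additively. So $J$ is a nonzero ideal.

As $B$ is semilocal, the normal subgroup generated by $e_{12}(J)$ is the congruence subgroup of level $J$. Hence $V$ is a representation of $G_\Sigma$, where $\sO_\Sigma=B/J$. It is algebraic because it is so on the root subgroups. Finally, $\sF_y$ and $V(\E)$ are both trivial on $\Gr_{x_0}$ and have the same descent datum, so they are isomorphic.
\end{proof}

\section{Nilpotent opers}\label{sec3}

\subsection{The spike divisor}

\begin{definition}\label{def-oper}
An \emph{oper of type $(D,y)$} is a rank $r$ bundle $H$ on $X$ with a connection $\nabla\colon H\to H\otimes\omega_X(D)$ with nilpotent residues, satisfying the following condition. One of $H$, $H^\vee$ has a line subbundle $\Lambda$ whose Wronskian
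\[
\Lambda^r\otimes\omega_X(D)^{-N}\longrightarrow(\det H)^{\pm1}
\]
has divisor $y$. The oper is \emph{nilpotent} if its $p$-curvature $\psi$ is nilpotent.
\end{definition}

Let $H$ be a nilpotent oper. At a point of $D$ the residue has a cyclic vector, so it is regular nilpotent. The value of $\psi$ at that point is $\mathrm{Res}^p-\mathrm{Res}=-\mathrm{Res}$. Hence $\psi$ is generically regular nilpotent.

The subbundles $H_i=\ker\psi^i$ therefore form a full horizontal flag. By Cartier descent, $H_i/H_{i-1}=F^*L_i$ with its canonical connection. Applying the Cartier operator to the superdiagonal entries of $\nabla$, we obtain maps
\[
b_i\colon L_{i+1}\longrightarrow L_i\otimes\omega_{X'}(D),\qquad 1\le i<r.
\]
They do not vanish on $D$. The \emph{spike divisor} is
\[
\Sp(H)=\sum_i\operatorname{div}(b_i).
\]
It does not change if we dualize $H$, or twist it by the Frobenius pull-back of a line bundle.

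\subsection{A local computation}\label{local}
We shall use the following construction twice. Let $K$ be a field and $P(\hbar)$ a square matrix over $K[[\hbar]]$ whose cokernel $\mathbf C$ is killed by $\hbar^r$. Then $\mathbf C/\hbar\mathbf C=\coker P(0)$. The map $v\mapsto P(\hbar)v/\hbar$ identifies $\ker P(0)$ with the kernel of $\hbar$ on $\mathbf C$. So multiplication by $\hbar^{r-1}$ defines a map
\[
\beta\colon\coker P(0)\longrightarrow\ker P(0),
\]
which is functorial in the two-term complex $P(\hbar)$.

Let $x\notin D$. Choose an \'etale coordinate $z$ near $x$ and a uniformizer $t$ at $x$. Put $O=\sO_{X',x}$, a discrete valuation ring with uniformizer $t^p$, and let $K$ be its fraction field. Consider
\[
\nabla_\hbar=\nabla+\hbar z^{p-1}dz\colon\ F_*H\longrightarrow F_*(H\otimes\omega_X).
\]
Let $\mathcal H^0$ and $\mathcal H^1$ be the kernel and the cokernel of $\nabla$ over $O$.

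\begin{lemma}\label{lem-local}
The cokernel of $\nabla_\hbar$ over $K[[\hbar]]$ is $K[\hbar]/(\hbar^r)$. If $w$ is the multiplicity of $x$ in $\Sp(H)$, then $\beta(\mathcal H^1)=t^{pw}\mathcal H^0$.
\end{lemma}

\begin{proof}
The determinant of $d+\hbar z^{p-1}dz$ on $F_*\sO_X$ is $\pm\hbar+O(\hbar^2)$. By means of the flag $H_\bullet$ we get $\det\nabla_\hbar=c\hbar^r+O(\hbar^{r+1})$ with $c\in O^\times$.

The de Rham complex of $F^*L_i$ is the sum of an acyclic complex and the zero map $O\to O$. If we remove the acyclic parts by row and column operations, $\nabla$ becomes a strictly upper triangular $r\times r$ matrix with superdiagonal $\pm b_i$. So $\nabla$ has corank one, which proves the first claim. Also, the product $\Delta$ of its nonzero elementary divisors has valuation $w$.

Put $\nabla$ in Smith normal form. The Schur complement of the nonzero block in $\nabla_\hbar$ is a unit times $\hbar^r/\Delta$, up to higher powers of $\hbar$. Thus $\beta$ sends a generator of $\mathcal H^1$ modulo torsion to $\Delta$ times a generator of $\mathcal H^0$.
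\end{proof}

\subsection{Dimension estimate}

\begin{proposition}\label{prop-generic}
For general $y$, every nilpotent oper of type $(D,y)$ has reduced spike divisor.
\end{proposition}

\begin{proof}
After dualizing and twisting, we may assume that $\Lambda\subset H$ and $0\le\deg\Lambda<p$. The triples $(H,\nabla,\Lambda)$, with $y$ varying, then form a stack of finite type. Stratify it by the degrees of the $L_i$ and by the multiplicities in the divisors $Z_i=\operatorname{div}(b_i)$. We bound the dimension of a stratum on which $Z=\sum Z_i$ has $\nu<\deg Z$ distinct points.

\emph{The connection.} The line bundle $L_1$ varies in a stack of dimension $g-1$, and the divisors $Z_i$ depend on $\nu$ parameters. Together they determine all the $L_i$ and $b_i$. Fix these data. Let $\mathfrak n\subset\mathcal End(H)$ be the bundle of endomorphisms that lower the flag. The deformations of the filtered connection which preserve the data are governed by the complex on $X'$
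\[
\mathcal A\colon\qquad F_*\mathfrak n\ \xrightarrow{\ \nabla\ }\ \ker\Big(F_*(\mathfrak n\otimes\omega_X(D))\longrightarrow\bigoplus_{i=1}^{r-1}\sO_{X'}(Z_i)\Big).
\]
The last arrow is the Cartier operator on the superdiagonal entries, and it is surjective.

A horizontal endomorphism commutes with $\psi$, which is generically regular. So the kernel of $\nabla$ on $F_*\mathfrak n$ has rank at most $r-1$, and the cokernel of $\mathcal A$ is torsion. Hence $\mathbb H^2(\mathcal A)=0$. The automorphism group is the affine space $1+\mathbb H^0(\mathcal A)$. The stack of these filtered connections therefore has dimension at most
\[
\dim\mathbb H^1(\mathcal A)-\dim\mathbb H^0(\mathcal A)=N\chi-\sum_i(\deg Z_i+1-g)=n-\deg Z.
\]
Altogether the pairs $(H,\nabla)$ vary in a stack of dimension at most
\[
(g-1)+\nu+n-\deg Z\le n+g-2.
\]

\emph{The line subbundle.} The derivatives of $\Lambda$ filter $H$ with quotients $\Lambda\otimes\omega_X(D)^{-i}$, the last of them twisted by $y$. So for every subbundle $H'\subset H$, the integer $r\deg H'-\operatorname{rk}H'\cdot\deg H$ is at most $r^2(m+r\chi)$, which is less than $p$.

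If $H'$ is horizontal, this integer is divisible by $p$, because all residues are nilpotent. Then it is not positive. Thus $(H,\nabla)$ is a semistable connection. In particular no proper step of the Harder--Narasimhan filtration of $H$ is horizontal, so consecutive slopes differ by at most $\chi$.

Since $\deg(H\otimes\Lambda^{-1})=m-N\chi$ and $m=2r^2\chi$, all slopes of $H\otimes\Lambda^{-1}$ exceed $2g-2$. Hence $H^1(X,H\otimes\Lambda^{-1})=0$. For given $H$, the possible subbundles $\Lambda$ form a family of dimension at most
\[
g+\big(m-N\chi-r(g-1)\big)-1=m-n.
\]

So our stratum has dimension at most $m+g-2$. Twisting by $F^*\operatorname{Pic}^0(X')$ changes neither $y$ nor the stratum, and the automorphisms of a triple are scalars. Therefore the nonempty fibers of the map $(H,\nabla,\Lambda)\mapsto y$ have dimension at least $g-1$, and its image has dimension at most $m-1$.
\end{proof}

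\section{The spectral description}\label{sec4}

Let $\B^-$ be the stack defined like $\B$, but with determinant $\sO(-x_0)$. We write $\sL$ and $\sW$ also for the corresponding bundles on $\B^-$. Fix a stable point $b\in\B^-(k)$, and let $M$ be the fiber of $F_*(\sL\otimes\sW)$ at $b$. Its dimension is $p^nr^m$, which is also the rank of $\sF_y$.

\subsection{Quantum Hitchin Hamiltonians}
Let $z$ be an \'etale coordinate on an open set $U_0\subset X\setminus(D\cup y)$. Let $\B^\sharp\to\B^-\times U_0$ be the torsor of frames of determinant one on the formal disc at $x\in U_0$, and put $t=z-z(x)$ and $\g=\mathfrak{sl}_r$. The Lie algebra $\g((t))$ acts on $\B^\sharp$. There is also a vector field $\tau$ lifting $\partial_z$, which acts on $\g((t))$ as $-\partial_t$.

The bundle $K_{\B^-}$ is the determinant of cohomology of the adjoint bundle, times lines attached to the flags. So the usual determinant construction \cite{BD,Fal03} lifts these vector fields to $\sL\otimes\sW$. We obtain an action of the affine Lie algebra of level $r(p-1)$. In $k$ this is the critical level $-r$.

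Let $E_{ab}$ be the traceless parts of the matrix units, and put
\[
\mathfrak D_{ab}=\delta_{ab}\tau-E_{ba}t^{-1},\qquad
\mathsf L=\cdet(\mathfrak D)=\sum_{w\in S_r}\operatorname{sgn}(w)\,\mathfrak D_{w(1)1}\cdots\mathfrak D_{w(r)r}.
\]
A direct computation shows that $\mathfrak D$ is a Manin matrix. This has two equivalent forms:
\begin{itemize}
\item for commuting variables $u_b$, the operators $\sum_b\mathfrak D_{ab}u_b$ commute;
\item for Grassmann variables $\xi_a$, the operators $\tilde\xi_b=\sum_a\xi_a\mathfrak D_{ab}$ anticommute.
\end{itemize}
In the second notation, $\tilde\xi_1\cdots\tilde\xi_r=\xi_1\cdots\xi_r\,\mathsf L$.

We need two results from characteristic zero.
\begin{itemize}
\item The coefficients of $\mathsf L$ in powers of $\tau$ are $\g[[t]]$-invariant vectors of the critical vacuum module. They are the generators of the Feigin--Frenkel center that correspond to the coefficients of an oper written as a scalar operator \cite{CT06,CM09}.
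\item The center acts on a Weyl module of highest weight $\lambda$ through the functions on opers with a regular singularity of type $\lambda$ and no monodromy \cite[Theorem 1]{FG10}.
\end{itemize}
We use the second result only for the vector representation and its dual. Both results then amount to finitely many identities over $\mathbb Q$, depending only on $r$. So they remain true for large $p$.

\begin{lemma}\label{lem-ham}
The operator $\mathsf L$ descends to $\B^-\times U_0$, where it has the form
\[
\mathsf L=\partial_z^r+a_2(x)\partial_z^{r-2}+\dots+a_r(x).
\]
The $a_i(x)$, for all $x$ and all coordinates, generate a commutative algebra $A$ of endomorphisms of $F_*(\sL\otimes\sW)$. For a character $\sigma$ of $A$ occurring in $M$, the scalar operator $\mathsf L_\sigma$ has the following local forms.
\begin{enumerate}
\item[(a)] At a point of $D$ it has a regular singularity, and all its exponents are equal.
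\item[(b)] At a point of $y$ it has a regular singularity without logarithms. Up to a common shift in $\mathbb F_p$, the exponents are $0,1,\dots,r-2,r$ or their negatives, with the same choice at all points of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Descent is the first result quoted above. The $a_i(x)$ are polynomials in first order operators, so they commute with $p$-th powers of functions. For $x\neq\tilde x$, the operators $a_i(x)$ and $a_j(\tilde x)$ come from the affine Lie algebras at these two points. Those commute on the stack with frames at both points. The case $x=\tilde x$ follows by continuity.

Near $x_1\in D$, use frames on the formal disc at $x_1$. The framed stack is the product of the flag variety with the framed stack without a flag at $x_1$. Accordingly, $E_{ba}t^{-1}$ is the sum of an operator regular at $x=x_1$ and of $E_{ba}/(z(x_1)-z(x))$, where $E_{ba}$ now acts on the flag variety. So the singularity is regular. The indicial polynomial is the Capelli determinant acting on the line bundle of weight $(p-1)\rho$. Up to sign and a common shift, its roots are the coordinates of $(p-1)\rho+\rho=p\rho$, which vanish in $k$. This proves (a).

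Near a point of $y$, a local section of $\sL\otimes\sW$ is a homomorphism from a Weyl module to the sections on the framed stack. The Laurent coefficients of the $a_i$ act on it through the center. So (b) is the second result quoted above.
\end{proof}

\subsection{The Hecke correspondence}
Pull back multiplication by $r$ on the Jacobian along $x\mapsto\sO(x_0-x)$. This gives a connected finite \'etale cover $U\to X\setminus D$ and a line bundle $\sN$ on $U\times X$ with $\sN^r\cong\sO(U\times x_0-\Gamma)$, where $\Gamma$ is the graph of $U\to X$. Here we use that $\operatorname{Pic}U$ is divisible.

Let $Z$ be the stack of triples $(\sE,x,u)$ with $\sE\in\B^-$, $x\in U$ and $u\subset E_x$ a line. Let $E_u\supset E$ be the sheaf of sections with at most a simple pole at $x$ in the direction $u$. We have maps
\[
\B\ \xleftarrow{\ q\ }\ Z\ \xrightarrow{\ \pi\ }\ \B^-\times U,\qquad q(\sE,x,u)=\sE_u\otimes\sN_x .
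\]
Both $\pi$ and $(q,x)\colon Z\to\B\times U$ are $\PP^{r-1}$-bundles. From now on we work over the stable locus of $\B^-$.

The bundle
\[
\sV=q^*(\sL\otimes\sW)\otimes K_\pi^{\,p}
\]
has a flat connection along the fibers of $q$, because $K_\pi^p$ is a Frobenius pull-back. Let $\sC=\sV\otimes\Omega^\bullet_{Z/\B}$ be its de Rham complex.

\begin{lemma}\label{lem-penrose}
Away from $y$, the term $\sC^i$ restricts on the fibers of $\pi$ to a sum of copies of $\sO(i-r)$. Hence the cohomology of $R\pi_*\sC$ consists of the kernel and the cokernel, in degrees $r-1$ and $r$, of the transgression
\[
\mathsf P\colon R^{r-1}\pi_*\sC^0\longrightarrow\pi_*\sC^r.
\]
Locally on $U$, both sides are isomorphic to $\sL\otimes\sW$. Up to sign, $\mathsf P$ is obtained from $\mathsf L$ by a substitution $\partial_z\mapsto\partial_z+f$, where $f$ is a function on $U$.
\end{lemma}

\begin{proof}
After passing to frames, $Z$ becomes $\B^\sharp\times\PP^{r-1}$. Consider the commuting vector fields $D_a=\sum_b\mathfrak D_{ab}u_b$, which have values in $\sO(1)$. For a covector $\phi$, the combination $\sum\phi_aD_a$ acts on $k((t))^r$ as
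\[
-\langle\phi,u\rangle\Big(\partial_t-\frac1{rt}\Big)-\frac{u\otimes\phi}{t}.
\]
This operator preserves the lattice $t^{1/r}\big(k[[t]]^r+k\,t^{-1}u\big)$, which is the lattice of $E_u\otimes\sN_x$. So the $D_a$ are tangent to the fibers of $q$. The combinations with $\langle\phi,u\rangle=0$ move $E$ inside $E_u$, and the others also move $x$. Thus the $D_a$ form a frame, and $\Omega_{Z/\B}\cong\sO(1)^r$ on the fibers of $\pi$.

In these frames, $q$ is translation by a loop in $\PGL_r((t))$ conjugate to $\operatorname{diag}(t^{-1},1,\dots,1)$. The determinant construction applies to such loops as well. Locally on $U$ it gives the standard isomorphism $q^*K_\B\cong\pi^*K_{\B^-}\otimes K_\pi^2$; compare \cite{BD,EFK}. This isomorphism intertwines the actions of the affine Lie algebras. Therefore $\sV\cong\pi^*(\sL\otimes\sW)\otimes K_\pi$, and the first claim follows.

The translation carries $D_a$ to the sum of $u_a\tau$ and an element of $\g[[t]]$. No central term appears, because the loop is homogeneous and $D_a$ has degree $-1$ in $t$. Such operators kill the sections pulled back from $\B$. Trivializing the line bundles that come from $U$, including the $\sN_{y_i}$, changes $\tau$ by a function $f$ on $U$. So the covariant derivative along $D_a$ is $D_a+fu_a$. We absorb $f$ into $\tau$.

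Evaluation on the $D_a$ now embeds $\sC$ into the Koszul complex with differential
\[
\sum_a\xi_aD_a=\sum_b\tilde\xi_bu_b.
\]
The substitution $\xi_b\mapsto\tilde\xi_b$ is a chain map to this complex from the exact Koszul complex with differential $\sum\xi_bu_b$. It is the identity in degree $0$ and equals $\cdet(\mathfrak D)$ in degree $r$. The transgression of the exact complex is $\pm1$, so $\mathsf P=\pm\cdet(\mathfrak D)$.
\end{proof}

\subsection{The $p$-curvature}
The Cartier isomorphism gives
\begin{equation}\label{cartier}
\mathcal H^i(F_*\sC)\cong q'^*\sF_y\otimes K_{\pi'}\otimes\Omega^i_{Z'/\B'}.
\end{equation}
Indeed, the Frobenius of $Z$ factors through $Z'\times_{\B'}\B$. The usual Cartier isomorphism applies to the first map, since $q$ is smooth and representable. For the second map we use flat base change and the vanishing in Proposition \ref{prop-eval}.

The terms and the cohomology sheaves of $F_*\sC$ are locally free. So \eqref{cartier} persists on the fiber $P=\PP^{r-1}\times U'$ over $b$. Let $K=k(U')$. On this fiber, $\mathsf P$ is a $K$-linear endomorphism of $M\otimes k(U)$.

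A modification away from $\Sigma$ does not change the frames along $\Sigma$. Hence the evaluation bundle $q'^*\sF_y$ is trivial on $P_K$, and we write it as $Q\otimes\sO$. By \eqref{cartier}, the two edge maps
\[
h\colon Q=H^{r-1}(P_K,Q\otimes K_{\pi'})\longrightarrow\ker\mathsf P,\qquad
h'\colon\coker\mathsf P\longrightarrow H^0(P_K,Q\otimes\sO)=Q
\]
are isomorphisms. Here $h'$ depends on a local coordinate $z$. Let $\mathsf P_\hbar$ be obtained from $\mathsf P$ by the substitution $\partial_z\mapsto\partial_z+\hbar z^{p-1}$.

\begin{proposition}\label{prop-katz}
The cokernel of $\mathsf P_\hbar$ over $K[[\hbar]]$ is a free $K[\hbar]/(\hbar^r)$-module of rank $\dim Q$. The map $\beta$ of Subsection \ref{local} equals $\pm h\circ h'$.
\end{proposition}

\begin{proof}
Let $\sC_0$ be the restriction of $F_*\sC$ to $P_K$. Give $\sC_0[[\hbar]]$ the differential $d+\hbar z^{p-1}dz\wedge$. By the proof of Lemma \ref{lem-penrose}, its hypercohomology is that of $\mathsf P_\hbar$. Using the canonical truncations $\tau_{\le i}$, filter it by the subcomplexes
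\[
G^j=\prod_{i\ge0}\hbar^i\,\tau_{\le i-j}\sC_0 .
\]
Then $G^{-r}$ is the whole complex, and $\hbar G^j\subset G^{j+1}$.

The Cartier operator sends $z^{p-1}dz$ to $dz$. So by \eqref{cartier}, $G^j/G^{j+1}$ is quasi-isomorphic to the part in degrees $\ge-j$ of the complex
\[
\big(Q\otimes K_{\pi'}\otimes\Omega^\bullet_{Z'/\B'},\ dz\wedge\big)\ =\ Q\otimes\big(\sO(-r)\to\sO(1-r)^r\to\dots\to\sO\big).
\]
This is an exact Koszul complex. Hence $G^0$ is acyclic.

For $-r\le j\le-1$, the hypercohomology of $G^j/G^{j+1}$ is $Q$, in degree $r$, and it comes from the last term. For $j<-1$, multiplication by $\hbar$ induces the identity from one of these copies of $Q$ to the next. This proves the first assertion. It also shows that the projection to the top copy is $h'$.

Let $v\in Q$, and represent $h(v)$ by a \v Cech cocycle $c$ with values in $\mathcal H^0(\sC_0)$. The corresponding element of $\coker\mathsf P_\hbar$ is the class of $z^{p-1}dz\wedge c$, which lies in $G^{-1}$. In the bottom copy of $Q$, this class is the transgression of $v$ in the exact Koszul complex, that is, $\pm v$. Hence $\beta=\pm hh'$.
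\end{proof}

Choose a maximal chain of ideals $\mathfrak a_0\supset\mathfrak a_1\supset\cdots$ in the image of $A$ in $\operatorname{End}(M)$, starting with the unit ideal. Let $M_i\subset M$ be the subspace killed by $\mathfrak a_i$. Then $A$ acts on $M_i/M_{i-1}$ by a character $\sigma_i$.

\begin{lemma}\label{lem-oper}
For each character $\sigma$ occurring in $M$, the equation $\mathsf L_\sigma=0$ defines a nilpotent oper $H_\sigma$ of type $(D,y)$. Up to sign, $\mathsf P_\sigma$ is conjugate to $\mathsf L_\sigma$ by a rational function on $U$.
\end{lemma}

\begin{proof}
A differential module over $k(U)$ is the sum of a part with invertible $p$-curvature and an iterated extension of trivial modules. So $\coker\mathsf P_{\sigma,\hbar}$ has length at most $r$, with equality only if the $p$-curvature is nilpotent. By Proposition \ref{prop-katz}, the total length is $r\dim Q=r\dim M$. Hence equality holds for every $\sigma$.

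The operator $\mathsf L_\sigma$ has no term of order $r-1$. Taking the trace of the $p$-curvature of $\mathsf P_\sigma$, we see that $\partial_z+f$ has $p$-curvature zero. So $f$ is a logarithmic derivative. This proves the last assertion, and shows that $\mathsf L_\sigma$ has nilpotent $p$-curvature.

The operator $\mathsf P$ does not depend on a coordinate. So the operators $\mathsf L_\sigma$ in two coordinates differ by left and right multiplication by rational functions. Comparing the terms of order $r$ and $r-1$, we may take these functions in $k(X)$. We obtain a differential module over $k(X)$ with a cyclic line.

At each point of $X$, conjugate by a power of the uniformizer to remove the common shift of the exponents. Lemma \ref{lem-ham} then provides a lattice on which the connection has a nilpotent residue at the points of $D$ and is regular elsewhere. By the list of exponents, the Wronskian of the cyclic line of the module, or of its dual, has divisor $y$.
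\end{proof}

\subsection{Proof of Theorem \ref{main-spec}}
Write $\sF_y=V(\E)$, so that $Q$ is a form of $V\otimes K$.

\emph{Step 1: a filtration of $Q$.} The isomorphism $h$ is defined over the whole stable locus of $(\B^-)'_K$, where it identifies $\pi'_*q'^*\sF_y$ with $\ker\mathsf P$. The algebra $A$ acts on $\ker\mathsf P$. Its action extends over the complement of the stable locus, which has codimension at least two.

After an extension of $K$, the bundle $\pi'_*q'^*\sF_y$ is the evaluation bundle attached to $V$. By \eqref{hom}, the action of $A$ on $Q$ commutes with $G_\Sigma$. So the subspace $Q_i$ killed by $\mathfrak a_i$ is a subrepresentation, and $h(Q_i)$ is the kernel of $\mathsf P$ on $M_i\otimes k(U)$.

A given composition factor $\bigotimes L(\lambda_x)$ of $V$ occurs in some $Q_i/Q_{i-1}$. We shall prove (a) for $H=H_\sigma$ with $\sigma=\sigma_i$. Fix a point $x$ of $U$, with uniformizer $t$. Let $O=\sO_{U',x}$, and let $w$ be the multiplicity of $\Sp(H)$ at the image of $x$.

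\emph{Step 2: integrality of $h$ and $h'$.} For $u\in\PP^{r-1}(k)$, the restriction of $q'^*\sF_y$ to $u\times\operatorname{Spec}O$ is a lattice $Q(u)\subset Q$. It contains $H^0(P_O,q'^*\sF_y)$. By the Gysin map, it is contained in the image of $H^{r-1}(P_O,q'^*\sF_y\otimes K_{\pi'})$.

Near $x$, after trivializing the line bundles that come from $U$, we have
\[
\pi^*\sW\subset q^*\sW\subset t^{-1}\pi^*\sW,
\]
whether or not $x$ lies over $y$. Let $\sC(a)$ be the complex obtained from $\sC$ by replacing $q^*\sW$ with $t^{a-j}\pi^*\sW$ in degree $j$. Then $\sC(r)\subset\sC\subset\sC(-1)$. As in Lemma \ref{lem-penrose}, the hypercohomology of $\sC(a)$ on $P_O$ is that of
\[
\mathsf P\colon M\otimes t^a\sO_{U,x}\longrightarrow M\otimes t^{a-r}\sO_{U,x}.
\]
The edge maps of $F_*\sC$ are defined over $O$. We conclude that, for all $u$,
\begin{equation}\label{integral}
h(Q(u))\subset M\otimes t^{-1}\sO_{U,x},\qquad h'(M\otimes\sO_{U,x})\subset Q(u).
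\end{equation}

\emph{Step 3: the scalar operator.} The function that conjugates $\mathsf P_\sigma$ into the normal form of Lemma \ref{lem-oper} may be multiplied by powers of $t^p$. So we may assume that its order at $x$ lies in $[-p/2,p/2]$. The lattice $H$ then differs from the lattice of jets for $\mathsf P_\sigma$ by powers of $t$ with exponent at most $p/2+c(r)$ in absolute value. The same holds for $H^\vee$ and the adjoint operator.

The connection on $H$ is regular at $x$. So the order of a rational horizontal section of $H$ is divisible by $p$. Since $p$ is large, every solution of $\mathsf P_\sigma$ in $t^{-1}\sO_{U,x}$ lies in $\mathcal H^0$.

The same argument applies to $H^\vee$. By Cartier duality, the horizontal sections of $H^\vee$ form the dual lattice of $\mathcal H^1$ modulo torsion. Likewise, the solutions of the adjoint operator in $\sO_{U,x}$ form the dual lattice of the image of $\sO_{U,x}$ in $\coker\mathsf P_\sigma$. Therefore this image contains $\mathcal H^1$ modulo torsion. Lemma \ref{lem-local} now gives
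\begin{equation}\label{scalar}
t^{pw}\big(\ker\mathsf P_\sigma\cap t^{-1}\sO_{U,x}\big)\subset\beta(\sO_{U,x}).
\end{equation}

\emph{Step 4: the bound on the weights.} Let $v\in Q(u)\cap Q_i$. By \eqref{integral} and \eqref{scalar}, there is $c\in M_i\otimes\sO_{U,x}$ such that
\[
t^{pw}h(v)\equiv\beta(c)\pmod{M_{i-1}\otimes k(U)}.
\]
By Proposition \ref{prop-katz}, $t^{pw}v\equiv\pm h'(c)$ modulo $Q_{i-1}$. By \eqref{integral} again, $h'(c)$ lies in $Q(\tilde u)$ for every $\tilde u$. So on $Q_i/Q_{i-1}$ the induced lattices satisfy
\begin{equation}\label{lattices}
t^{pw}\,Q(u)\subset Q(\tilde u)\qquad\text{for all }u,\tilde u.
\end{equation}

Take for $u$ and $\tilde u$ the first and the last coordinate lines. Choose frames along $\Sigma$ of the two modified bundles, adapted to these coordinates. They differ by an element of $G_\Sigma(K)$ whose value at the point under $x$ is $\operatorname{diag}(t^{-p},1,\dots,1,t^p)$, up to units, and whose components at the other points of $\Sigma$ are trivial.

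On our composition factor, this element has an eigenvalue of valuation $-(\lambda_{x,1}-\lambda_{x,r})$ in $K$. By \eqref{lattices}, its eigenvalues on $Q_i/Q_{i-1}$ have valuation at least $-w$. So $\lambda_{x,1}-\lambda_{x,r}\le w$. As $U$ surjects onto $X\setminus D$ and $\Sigma$ misses $D$, this proves (a).

\emph{Step 5: general $y$.} By Proposition \ref{prop-generic}, we now have $\lambda_{x,1}-\lambda_{x,r}\le1$ for all $x$. Thus each $L(\lambda_x)$ is an exterior power $\wedge^{i_x}k^r$ with $0\le i_x<r$.

Decompose $V$ under the central subgroup $\prod_x\mu_r$ of $G_\Sigma$. The invariant summand has only trivial composition factors. Since $G_\Sigma$ is perfect, it acts trivially on that summand. The other summands have no invariants. By \eqref{hom}, the invariant summand gives the subbundle $H^0(\sF_y)\otimes\sO$. This proves (b). \qed

\section{Splitting of theta functions and the $F$-signature}\label{sec5}

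In this section $F$ is the absolute Frobenius and $K=K_\M$. Since $r$ divides $m$, the bundle $\sW$ descends to $\M^s$, and we extend it to a reflexive sheaf on $\M$. There is a constant $c=c(r,g,|D|)$ such that, for large $p$ and all $(X,D)$:
\begin{enumerate}
\item[(i)] $-cK$ is a very ample Cartier divisor;
\item[(ii)] $H^i(\M,-aK)=0$ for $i>0$ and $a\ge c$;
\item[(iii)] for general $y$, $H^0(\M,\sW(-aK))\ne0$ for all $a\ge c$.
\end{enumerate}
This follows from Serre's theorems, applied over a finite stratification of the family of pointed curves and spread out over $\mathbb Z$. For (iii) it is enough to spread out one section for each $a$ with $c\le a<2c$. In the same way, $\dim R_j$ is the same as in characteristic zero for $j\ge c$. So by the Appendix,
\begin{equation}\label{growth}
\dim R_j\sim\gamma\,(2j)^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-split}]
First let $e=1$ and $0\neq f\in R_j$, where $j\le\frac{p-1}2-c$. Choose $y$ general. By (iii) there is a nonzero section $v$ of $\sW(-(\frac{p-1}2-j)K)$. The composite
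\[
\sO\ \xrightarrow{\ f\ }\ F_*\sO(-jK)\ \xrightarrow{\ v\ }\ F_*(\sL\otimes\sW)
\]
is nonzero. By Theorem \ref{main-spec}(b) it has a left inverse on $\M^s$, and therefore on $\M$. So $f$ is $p$-split.

Now let $e\ge2$ and $0\ne f\in R_j$. Write $j=j_0+cp^{e-1}j_1$ with $0\le j_0<cp^{e-1}$, and put $\sG=F^{e-1}_*\sO(-j_0K)$. Then $f$ is a nonzero section of $\sG(-cj_1K)$. By duality,
\[
\sG^\vee=F^{e-1}_*\sO\big(-(p^{e-1}-1-j_0)K\big).
\]
By (ii), the sheaf $\sG^\vee(-c(n+2)K)$ is $0$-regular with respect to $-cK$. So it is globally generated, and there is a map $\sG\to\sO(-c(n+2)K)$ that sends $f$ to a nonzero element $f_1$ of $R$.

The degree of $f_1$ is $c(j_1+n+2)$, which is at most $j/p^{e-1}+c(n+2)$. Take $C\ge c(n+3)+1$. If $j\le(\frac12-\frac Cp)p^e$, this degree is at most $\frac{p-1}2-c$. Then $f_1$ is $p$-split by the first part. Composing the two maps shows that $f$ is $p^e$-split.
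\end{proof}

\begin{proof}[Proof of Theorem \ref{main-sig}]
Put $q=p^e$, and let $I_j\subset R_j$ be the subspace of elements that are not $q$-split. The free rank of $F^e_*R$ is $a_e=\sum_j\dim(R_j/I_j)$; see \cite{Tuc12,Pan23}. By duality,
\[
\Hom\big(F^e_*\sO(-jK),\sO\big)=R_{q-1-j}.
\]
So $I_j$ is the left kernel of the trace pairing $R_j\times R_{q-1-j}\to k$. Hence $\dim(R_j/I_j)$ vanishes for $j\ge q$, and it is invariant under $j\mapsto q-1-j$. Theorem \ref{main-split} gives
\[
2\sum_{j\le(\frac12-\frac Cp)q}\dim R_j\ \le\ a_e\ \le\ 2\sum_{j\le q/2}\dim R_j.
\]
Divide by $q^{n+1}$ and let $e\to\infty$. By \eqref{growth},
\[
\Big(1-\frac{2C}p\Big)^{n+1}\frac{\gamma}{n+1}\ \le\ s(R)\ \le\ \frac{\gamma}{n+1}.
\]
Finally, \eqref{growth} also says that $(-K)^n=2^n\,n!\,\gamma$.
\end{proof}

\section{Appendix}

We check \eqref{growth} in characteristic zero. This is an instance of Witten's volume formula \cite{Wit91}. Put $\kappa=2j+1$. The space $R_j$ is dual to the space of conformal blocks of level $r(\kappa-1)$, with weight $(\kappa-1)\rho$ at each point of $D$ \cite{Pau96}. The formulas of Verlinde and Weyl give
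\[
\dim R_j=\big(r(r\kappa)^{r-1}\big)^{g-1}\sum_{r\kappa>\mu_1>\dots>\mu_r=0}\ \prod_{a<b}
\frac{\big(2\sin\frac{\pi(\mu_a-\mu_b)}r\big)^{|D|}}{\big(2\sin\frac{\pi(\mu_a-\mu_b)}{r\kappa}\big)^{\chi}}.
\]
The product $\prod_{a<b}2\sin(\pi(\mu_a-\mu_b)/r)$ vanishes unless the $\mu_a$ are distinct modulo $r$. In that case it equals $\epsilon(\mu)r^{r/2}$.

Since $(\kappa-1)\rho$ lies in the root lattice, the summand is invariant under the cyclic rotation of the $r$ gaps
\[
\mu_1-\mu_2,\ \dots,\ \mu_{r-1}-\mu_r,\ r\kappa-\mu_1.
\]
So the sum is asymptotically $r$ times its part where the last gap is the largest. On that part, each sine in the denominator is at least a constant times $(\mu_a-\mu_b)/\kappa$.

The series $\sum_\mu\prod_{a<b}(\mu_a-\mu_b)^{-\chi}$ converges for $\chi>2/r$ \cite[Theorem 5.1]{LL08}, and this inequality follows from $(r-1)\chi\ge3$. By dominated convergence,
\[
\lim_{j\to\infty}\frac{\dim R_j}{\kappa^n}
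=r\cdot r^{r(g-1)}\cdot r^{r|D|/2}\Big(\frac r{2\pi}\Big)^{N\chi}\sum_\mu\frac{\epsilon(\mu)^{|D|}}{\prod_{a<b}(\mu_a-\mu_b)^\chi},
\]
which is the number $\gamma$ in \eqref{gamma}.

\end{document}
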